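\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\title[Rational curves on elliptic surfaces]{Rational curves on elliptic surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all rational curves, and more generally all curves of $p$-rank zero, on the generic jacobian elliptic surface of height at least $3$ over $\PP^1$ in any characteristic $p>0$. We also bound the genus of the other multisections from below.
\end{abstract}

\maketitle

\section{Introduction}

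The rational curves on an elliptic surface over $\PP^1$ govern the growth of its Mordell--Weil group under base changes by $\PP^1$. Ulmer proved that a very general complex jacobian elliptic surface of height $n\geq 3$ has no rational curves besides the zero section and the singular fibres \cite{U17}. The infinitesimal methods behind results of this kind break down in characteristic $p$, where rational curves can even cover surfaces of non-negative Kodaira dimension (see \cite{Zou} for K3 surfaces). Moreover, every non-isotrivial elliptic curve over $\F_q(t)$ attains arbitrarily large analytic rank over rational extensions \cite{U07}. To our knowledge, it has remained open whether Ulmer's theorem holds in any positive characteristic.

We answer this question in all characteristics. Let $k$ be algebraically closed of characteristic $p>0$, and consider the elliptic surface
\begin{equation}\label{eq:W}
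S_a:\quad y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad a_i\in k[t],\ \deg a_i\leq in.
\end{equation}
We call $a=(a_i)$ \emph{generic of height $n$} if all its coefficients are algebraically independent over $\F_p$. For uncountable $k$ this holds for very general $a$. Besides the zero section $O$, characteristic $2$ provides one more rational multisection: the curve $T$ of points of order $2$, given by $a_1x+a_3=0$, which is purely inseparable of degree $2$ over the base. The genus and the $p$-rank of an irreducible curve will always be those of its normalisation.

\begin{Theorem}\label{thm}
Let $a$ be generic of height $n\geq 3$. Let $C\subset S_a$ be an irreducible multisection other than $O$ and, if $p=2$, other than $T$. Then
\begin{enumerate}
\item $C$ has positive $p$-rank;
\item $C$ has genus at least $n/3$.
\end{enumerate}
\end{Theorem}

There is no assumption on the degree, separability or tameness of $C\to\PP^1$. Note that (1) excludes curves of arbitrarily large genus.

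\begin{Corollary}\label{cor}
Let $a$ be generic of height $n\geq 3$, and let $E/k(t)$ be the generic fibre of $S_a$.
\begin{enumerate}
\item The rational curves on $S_a$ are the $12n$ singular fibres, $O$ and, if $p=2$, $T$. For $n\geq 4$ every curve of genus one is a fibre.
\item Let $L/k(t)$ be a finite extension of $p$-rank zero or of genus less than $n/3$. Then $E(L)=0$, unless $p=2$ and $L/k(t)$ is inseparable, in which case $E(L)\cong\Z/2\Z$.
\item $E$ has no non-zero point over the maximal pro-$p$ extension of $k(t)$ unramified outside any one given place.
\end{enumerate}
\end{Corollary}

The main step is to place $S_a$ inside an ordinary Calabi--Yau $n$-fold in such a way that $C$ passes through a generic point. This adapts an idea of Riedl and Yang for hypersurfaces \cite{RY}; see Riedl--Woolf \cite{RW} for rational curves on complete intersections in characteristic $p$. The step fails for multisections pulled back from the universal Weierstrass curve, such as the torsion multisections. We treat those by degenerating the base.

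Section \ref{s:prelim} fixes notation and recalls the tools. Section \ref{s:CY} deals with the Calabi--Yau variety. The two kinds of multisections occupy Sections \ref{s:free} and \ref{s:mod}, and the proofs are completed in \ref{ss:thm} and \ref{ss:cor}. The limits of the result are discussed in \ref{ss:opt}.

\section{Weierstrass models and curves}\label{s:prelim}

Put $k_0=\bar\F_p$. Enlarging $k$, we assume that it has infinite transcendence degree over $k_0$. Points and curves are defined over $k$ unless stated otherwise. A point is \emph{generic} in a variety over a subfield $k'\subset k$ if it lies in no proper closed $k'$-subvariety. The \emph{locus} of a point over $k'$ is the closed $k'$-subvariety in which it is generic.

\subsection{Weierstrass models}\label{ss:W}

Let $A=(A_1,A_2,A_3,A_4,A_6)$ consist of polynomials in $r$ variables with $\deg A_i\leq in$. Equation \eqref{eq:W} defines a projective Weierstrass model
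\[
\pi\colon X_A\to\PP^r\qquad\text{with}\qquad R^1\pi_*\OO=\OO(-n).
\]
If $A$ is generic over $k_0$, then $X_A$ is smooth. Indeed, it is always smooth along the zero section. A singularity at a given point $(v,x,y)$ imposes $r+3$ independent conditions on $A$, as it determines $A_3(v),A_4(v),A_6(v)$ and the first derivatives of $A_6$ at $v$. But $(v,x,y)$ has only $r+2$ parameters.

For $r=1$ we write $V_n$ for the affine space of all $a$. Cuspidal cubics have codimension two among Weierstrass cubics. Hence the generic $S_a$ has exactly $12n$ singular fibres, all of type $I_1$.

\subsection{The $p$-rank}\label{ss:p}

On a proper scheme $Y$ over an algebraically closed field, the Artin--Schreier sequence identifies $H^i(Y,\Z/p)$ with the Frobenius invariants in $H^i(Y,\OO_Y)$. In particular this group vanishes for $i>\dim Y$. The $p$-rank of a smooth curve $D$ is $\dim H^1(D,\Z/p)$. It is at most the genus. If $D$ dominates $D'$, then genus and $p$-rank of $D'$ are at most those of $D$, with equality for purely inseparable maps. In a family of connected nodal curves, the vanishing of $H^1(D,\Z/p)$ is a closed condition, since it means that Frobenius is nilpotent on $H^1(D,\OO_D)$.

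\subsection{Degenerating curves}

We need two results which hold in any characteristic. Let $X$ be a projective variety over an algebraically closed field.

\begin{Theorem}[Abramovich--Oort \cite{AO}]\label{thm:AO}
Stable maps to $X$ of fixed genus, degree and number of marked points form a proper algebraic stack with projective coarse moduli space.
\end{Theorem}

In particular, a family of non-constant maps from smooth curves to $X$ extends to a family of stable maps over a projective base, after a generically finite base change.

\begin{Theorem}[Mori, see {\cite[Prop.~3.1]{De}}]\label{thm:Mori}
Let $(D,c)$ be a smooth projective pointed curve and $\xi\in X$. If the scheme of morphisms $D\to X$ sending $c$ to $\xi$ has positive dimension at a non-constant morphism, then $\xi$ lies on a rational curve in $X$.
\end{Theorem}

\subsection{Two kinds of multisections}\label{ss:two}

Regard \eqref{eq:W} as an equation in seven variables. It defines the affine universal Weierstrass curve $\mathcal W\to\A^5$. Solving for $a_6$ shows that $\mathcal W\cong\A^6$. We let $\Gm$ act with weights $i,2,3$ on $a_i,x,y$.

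Let $a$ be generic of height $n$, and let $C\neq O$ be an irreducible multisection of $S_a$. Both are defined over some finitely generated extension $k_1/k_0$. Choose a generic point $(t_0,x_0,y_0)$ of $C$ over $k_1$, and $\lambda$ transcendental over $k_1(t_0)$. Put
\[
z=\lambda\cdot(a(t_0),x_0,y_0)\in\mathcal W(k),
\]
and let $\Gamma\subset\mathcal W$ be the locus of $z$ over $k_0$. It is $\Gm$-stable by the choice of $\lambda$. Since $t_0$ is transcendental over $k_1$, the tuple $a$ stays generic over $k_0(t_0)$. Thus $a(t_0)$ is generic in $\A^5$, and $\Gamma$ dominates $\A^5$. We call $C$ \emph{free} if $\Gamma=\mathcal W$, and \emph{modular} if $\dim\Gamma=5$.

\section{An ordinary Calabi--Yau variety}\label{s:CY}

From now on $n\geq 3$. Let $\mathcal A$ be the affine space of all $A$ as in \ref{ss:W} with $r=n-1$. In this section $A\in\mathcal A(k)$ is generic over $k_0$, so $X=X_A$ is smooth of dimension $n$.

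\begin{Lemma}\label{lem:ord}
We have $H^n_{\text{\rm \'et}}(X,\Z_p)\cong\Z_p$.
\end{Lemma}

\begin{proof}
The Leray spectral sequence gives $H^{n-1}(X,\OO)=0$ and
\[
H^n(X,\OO)=H^{n-1}(\PP^{n-1},\OO(-n))=k\cdot(v_0\cdots v_{n-1})^{-1}
\]
in homogeneous coordinates $v_j$. Frobenius acts on $R^1\pi_*\OO$ through the Hasse invariant $H(A)$, the coefficient of $(xyw)^{p-1}$ in the $(p-1)$-st power of the Weierstrass cubic homogenised by $w$. Hence it multiplies the above generator by the coefficient of $(v_0\cdots v_{n-1})^{p-1}$ in $H(A)$. This is a polynomial function on $\mathcal A$. It equals $1$ at $A=(v_0\cdots v_{n-1},0,0,0,0)$, where $H(A)=A_1^{p-1}$. So it is non-zero for generic $A$.

By \ref{ss:p}, the group $H^i(X,\Z/p)$ has order $p$ for $i=n$ and vanishes for $i=n\pm1$. It follows that $H^n(X,\Z/p^m)\cong\Z/p^m$ with surjective transition maps.
\end{proof}

Ordinary varieties with trivial canonical bundle are known not to be uniruled \cite{PZ}. We need the following stronger property.

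\begin{Proposition}\label{prop:CY}
Let $\xi\in X(k)$ be generic over $k_0(A)$. Then no curve of $p$-rank zero in $X$ passes through $\xi$.
\end{Proposition}

\begin{proof}
Assume the contrary and spread out the normalisation of such a curve over the algebraic closure of $k_0(A)$. We obtain a family $\mathcal D\to B$ of smooth projective curves of $p$-rank zero, with a dominant morphism $\mathcal D\to X$ which is non-constant on each curve. The fibres of $\mathcal D\to X$ are quasi-finite over $B$, and generically of dimension $\dim B+1-n$. Cutting $B$ by that many general hypersurfaces through a general point, we may therefore assume that $\dim B=n-1$.

By Theorem \ref{thm:AO} we may further assume that $B$ is projective, if we allow nodal fibres. By \ref{ss:p} all fibres $D$ satisfy $H^i(D,\Z/p)=0$ for $i>0$. Proper base change gives
\[
H^n(\mathcal D,\Z/p)=H^n(B,\Z/p)=0,
\]
and thus $H^n(\mathcal D,\Z_p)=0$.

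Choose a smooth projective alteration $Y\to\mathcal D$ \cite{dJ}. The composite $Y\to X$ is surjective and generically finite. By Poincar\'e duality, pull-back is injective on crystalline cohomology tensored with $\Q$. For smooth projective varieties, $H^n_{\text{\rm \'et}}(-,\Q_p)$ is functorially the subspace of Frobenius invariants in that cohomology \cite[II.5]{Il}. Hence $H^n(X,\Q_p)\to H^n(Y,\Q_p)$ is injective. But it factors through $H^n(\mathcal D,\Q_p)=0$, contradicting Lemma \ref{lem:ord}.
\end{proof}

\section{Free multisections}\label{s:free}

Throughout this section $C\subset S_a$ is free, and we keep the notation of \ref{ss:two}.

\subsection{A weighted cone}

Write $z=(\alpha,P)$ with $\alpha\in\A^5$ and $P=(\lambda^2x_0,\lambda^3y_0)$. Let $\mu$ be transcendental over $k_1(t_0,\lambda)$ and put
\[
b_i(t)=\lambda^ia_i(t_0+\mu t).
\]
This applies a linear automorphism of $V_n$ defined over $k_0(t_0,\lambda,\mu)$, a field over which $a$ is generic. So $b$ is again generic. The isomorphism $S_a\cong S_b$ identifies $C$ with a multisection through the point $P$ of the fibre at $t=0$.

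Let $k_2$ be the algebraic closure of $k_0(z)$, and consider the affine space
\[
F=\{q\in V_n:\ q(0)=\alpha\}.
\]
Let $R\subset F$ be the locus of $b$ over $k_2$. Since $b$ is generic in $F$ over $k_0(\alpha)$, and $k_2$ has transcendence degree one over $k_0(\alpha)$, the codimension of $R$ is at most one. By the choice of $\mu$, it is stable under the $\Gm$-action $q(t)\mapsto q(\nu t)$. The coordinates on $F$ are the coefficients of $t^m$ for $m\geq1$, and these have weight $m$. We conclude that
\begin{equation}\label{eq:h}
R=\{h=0\},\quad\text{with $h$ zero or weighted homogeneous of positive degree.}
\end{equation}

\subsection{Embedding the surface}

\begin{Proposition}\label{prop:embed}
There are $A\in\mathcal A(k)$ and $v\in k^{n-1}\setminus\{0\}$ such that
\begin{enumerate}
\item $A(tv)=b(t)$, so $S_b$ is the restriction of $X_A$ to the line $\ell$ through the origin with direction $v$;
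\item the point $[v]\in\PP^{n-2}$ has transcendence degree at least $n-3$ over $k_2(A)$;
\item no curve of $p$-rank zero in $X_A$ passes through $\xi=(0,P)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\mathcal A_\alpha=\{A\in\mathcal A: A(0)=\alpha\}$ and define over $k_2$
\[
Z=\{(A,v)\in\mathcal A_\alpha\times(\A^{n-1}\setminus\{0\}):\ A(tv)\in R\}.
\]
For each $v\neq0$, the restriction map $\mathcal A_\alpha\to F$ is affine linear and surjective. Hence $Z$ is a bundle of affine spaces over $R\times(\A^{n-1}\setminus\{0\})$. In particular it is irreducible, and we can choose a generic point $(A,v)$ of $Z$ over $k_2$ lying above $b$. This gives (1).

For any fixed member of $\mathcal A_\alpha$, \eqref{eq:h} shows that the fibre of $Z\to\mathcal A_\alpha$ is cut out by one polynomial in $v$ which is zero or homogeneous of positive degree. As $n-1\geq2$, the fibre is non-empty, of dimension at least $n-2$. Therefore our $A$ is generic in $\mathcal A_\alpha$ over $k_2$, and (2) holds.

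Now we use that $C$ is free. Since $z$ is generic in $\mathcal W$, the pair $(A,P)$ is generic in $\mathcal A\times_{\A^5}\mathcal W$ over $k_0$. That is, $A$ is generic in $\mathcal A$, and $P$ is transcendental over $k_0(A)$. Choose $u\in\A^{n-1}$ generic over $k_2(A)$ and let $A'$ be the translate of $A$ with $A'(\,\cdot+u)=A$. Then $A'$ is generic over $k_0(u)$, so $u$ is generic over $k_0(A')$. Moreover $P$ is transcendental over $k_0(A',u)=k_0(A,u)$. Thus $(u,P)$ is a generic point of $X_{A'}$ over $k_0(A')$. The translation $X_A\cong X_{A'}$ sends $\xi$ to this point, and (3) follows from Proposition \ref{prop:CY}.
\end{proof}

\subsection{The $p$-rank and the genus}

\begin{Proposition}\label{prop:free}
A free multisection has positive $p$-rank and genus $g\geq n/3$.
\end{Proposition}

\begin{proof}
We have $\xi\in C\subset X_A$, so the first claim follows from Proposition \ref{prop:embed}(3). In particular $g\geq1$.

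Let $f\colon D\to X_A$ be the normalisation map of $C$, and pick $c\in D$ above $\xi$. Let $m\in M_{g,1}(k)$ be the moduli point of $(D,c)$. Denote by $k_3$ and $k_4$ the algebraic closures of $k_2(A)$ and $k_3(m)$. Then $(X_A,\xi)$ is defined over $k_3$, and $(D,c)$ descends to $k_4$.

The map $f$ is also defined over $k_4$. Otherwise its locus over $k_4$ in the scheme of pointed morphisms would have positive dimension, and Theorem \ref{thm:Mori} would produce a rational curve through $\xi$. Hence the line $\ell=\pi(f(D))$ is defined over $k_4$. By Proposition \ref{prop:embed}(2),
\[
\operatorname{trdeg}(k_4/k_3)\geq n-3.
\]

Suppose that $m$ is generic in $M_{g,1}$ over $k_3$. Consider the locus of $[f]$ over $k_3$ in the space of one-pointed stable maps. All its members send the marked point to $\xi$. By Theorem \ref{thm:AO} it surjects onto $\overline M_{g,1}$. So it contains a map whose domain has only rational components. The image is a connected curve through $\xi$, and once more $\xi$ lies on a rational curve. This contradiction shows that
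\[
\operatorname{trdeg}(k_4/k_3)\leq\dim M_{g,1}-1=3g-3.
\]
Together the two inequalities give $n\leq3g$.
\end{proof}

\section{Modular multisections}\label{s:mod}

Now let $C$ be modular, and let $e$ be the separable degree of $\Gamma\to\A^5$. The point $(a(t_0),x_0,y_0)$ lies on $\Gamma$ above a generic point of $\A^5$, so it is generic in $\Gamma$.

\subsection{The purely inseparable case}

\begin{Lemma}\label{lem:insep}
If $e=1$, then $p=2$ and $C=T$.
\end{Lemma}

\begin{proof}
Let $\mathcal E$ be the universal Weierstrass curve over $K=k_0(\A^5)$. The coordinate ring of $\mathcal E\setminus\{O\}$ is a localisation of that of $\mathcal W\cong\A^6$, hence factorial. Therefore $\mathcal E(K)=0$.

By assumption, $\Gamma$ defines a point $Q\neq0$ in $\mathcal E(K^{1/p^m})$ for some $m$. Multiplication by $p^m$ factors through the $m$-th relative Frobenius, so $p^mQ\in\mathcal E(K)=0$. Thus $Q$ has order $p^r>1$ and is fixed by $\operatorname{Aut}(\bar K/K)$. By Igusa's theorem \cite{Ig}, \cite[\S12.6]{KM}, this group acts on $\mathcal E[p^r](\bar K)\cong\Z/p^r$ through all of $(\Z/p^r)^\times$. This forces $p^r=2$.
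\end{proof}

\subsection{Irreducibility}

Over a dense open $k_0$-subset $U\subset\A^5$, the map $\Gamma\to\A^5$ is a finite universal homeomorphism followed by a connected finite \'etale cover $\Gamma'\to U$ of degree $e$. We view the points of $V_m$ as maps $\A^1\to\A^5$. The next lemma follows the usual proof of Bertini's irreducibility theorem.

\begin{Lemma}\label{lem:irr}
If $q$ is generic of height $m\geq1$, then the curve $q^*\Gamma'$ is geometrically irreducible.
\end{Lemma}

\begin{proof}
These curves form a smooth family $Y\to V_m$. The points of $Y\times_{V_m}Y$ are the tuples $(q,t,t',\gamma,\gamma')$ with $\gamma,\gamma'\in\Gamma'$ above $q(t),q(t')$. The subset $t\neq t'$ is dense. The values of $q$ at two distinct points can be prescribed independently, so this subset is a bundle of affine spaces over $\{t\neq t'\}\times\Gamma'\times\Gamma'$. Hence $Y\times_{V_m}Y$ is irreducible, which implies the claim.
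\end{proof}

It follows that $C$ is birationally a purely inseparable cover of $a^*\Gamma'$. So the two curves have the same $p$-rank. As $\Gamma'$ is defined over $k_0$, this number is the same for all generic points of $V_n$, over any field. We are free to choose a convenient one.

\subsection{Degeneration of the base}

\begin{Proposition}\label{prop:mod}
The $p$-rank of $C$ is at least $(e-1)(n-1)$.
\end{Proposition}

\begin{proof}
Fix distinct $t_1,\dots,t_n\in k_0$ and elements $c_i,c_{ijm}\in k$ algebraically independent over $k_0$. Over $k((s))$ put
\[
\beta_i=c_i+\sum_{j=1}^n\sum_{m=1}^i c_{ijm}\Big(\frac{s}{t-t_j}\Big)^m,\qquad
\tilde a_i=\beta_i\prod_{j=1}^n(t-t_j)^i.
\]
By partial fractions, $\tilde a$ is generic of height $n$. Since $\Gamma$ is $\Gm$-stable, its geometric fibres over $\tilde a$ and $\beta$ are isomorphic as Galois sets over $k((s))(t)$. So $\tilde a^*\Gamma'$ and $\beta^*\Gamma'$ are birational.

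Let $\mathcal P$ be the blow-up of $\PP^1_{k[[s]]}$ in the points $t=t_j$ of the closed fibre. Its closed fibre consists of the strict transform $P_0$ and $n$ disjoint lines $P_j$, each meeting $P_0$ once. The map $\beta$ is regular away from the strict transforms of the sections $t=t_j$. On $P_0$ it is constant with value $(c_i)\in U$. On $P_j$, with coordinate $s/(t-t_j)$, it is generic of height one.

Let $\mathcal D$ be the normalisation of $\mathcal P$ in the function field of $\beta^*\Gamma'$. It is finite and flat over $\mathcal P$, and \'etale over $\beta^{-1}(U)$. Its closed fibre $\mathcal D_0$ contains $e$ disjoint copies of $P_0$. By Lemma \ref{lem:irr}, it has exactly one component over each $P_j$, and this component meets each copy of $P_0$ in one point. The dual graph is thus the complete bipartite graph on $e$ and $n$ vertices. By the Mayer--Vietoris sequence and proper base change,
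\[
\dim H^1(\mathcal D,\Z/p)=\dim H^1(\mathcal D_0,\Z/p)\geq(e-1)(n-1).
\]

It remains to see that a non-trivial $\Z/p$-cover of $\mathcal D$ stays non-trivial over the geometric generic function field. The cover is normal and connected, hence integral. Its closed fibre has a point where it is smooth over $k[[s]]$, so by Hensel's lemma its generic fibre has a smooth $k((s))$-point. Therefore the generic fibre is geometrically irreducible, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}\label{ss:thm}

If $C$ is free, apply Proposition \ref{prop:free}. If $C$ is modular, then $e\geq2$ by Lemma \ref{lem:insep}, as we have excluded $T$. By Proposition \ref{prop:mod}, the $p$-rank of $C$, and hence also its genus, is at least $n-1\geq n/3$. \qed

\subsection{Proof of Corollary \ref{cor}}\label{ss:cor}

Part (1) follows from Theorem \ref{thm} and the description of the fibres in \ref{ss:W}.

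For (2), a point of $E(L)$ gives a multisection dominated by the curve with function field $L$. By \ref{ss:p} and Theorem \ref{thm}, this multisection is $O$ or $T$. The function field of $T$ is $k(\sqrt t)$, and $L$ contains it exactly when $L/k(t)$ is inseparable.

For (3), let $D\to\PP^1$ be a connected Galois cover whose group $G$ is a $p$-group, branched at a single point with inertia group $I$. The Deuring--Shafarevich formula \cite{Su} gives the $p$-rank of $D$ as $1-[G:I]$. This must be zero, so (2) applies. \qed

\subsection{Limits of the result}\label{ss:opt}

The condition $n\geq3$ is necessary. For $n=1$ the surface is rational. For $n=2$ it is a non-isotrivial elliptic K3 surface, and so contains infinitely many rational curves \cite{Ta}.

Some transcendence should be necessary too. By \cite{U07}, the conjecture of Birch and Swinnerton-Dyer implies that Corollary \ref{cor}(2) fails for every non-isotrivial elliptic curve over $\bar\F_p(t)$. Our proof says nothing about ground fields of small positive transcendence degree.

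Finally, we do not claim that the bound $n/3$ is sharp. The bisections $x=\phi(t)$ with $\deg\phi\leq2n$ have arithmetic genus $3n-1$ and depend on $2n+1$ parameters. This count suggests, but does not prove, that the optimal bound is $n-2$.

\end{document}
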